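\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^2}

\title[Doubles of decorated surfaces and Fuchsian groups]{Doubles of decorated surfaces and cocompact Fuchsian subgroups of $S$-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset\PSL_2(\R)$ be the projective norm one group of an $S$-order in a quaternion algebra, for instance $\PSL_2(\Z[1/p])$ or a Hilbert modular group, and suppose that it is not commensurable with a conjugate of $\PSL_2(\Z)$. We prove that every compact hyperbolic surface with geodesic boundary and holonomy in $\Gamma$ embeds in a closed hyperbolic surface with holonomy in $\Gamma$. The obstruction to such an embedding is a linear functional on closed geodesics, and we remove it in two steps:
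\begin{enumerate}
\item a mirror symmetry makes it almost vanish on most pairs of pants with long boundary;
\item it then induces a cocycle on a groupoid of doubles, and doubling a pair of pants shows that it vanishes on every surface.
\end{enumerate}
It follows that $\PSL_2(\Z[1/p])$ contains a closed surface group for every prime $p$, and that $\Z$ is the only ring of real algebraic numbers over which no closed hyperbolic surface is defined. We also determine which trace fields, quaternion algebras and sets of denominators occur together for closed hyperbolic surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The modular group is virtually free, so it contains no closed surface group. On the other hand, the cocompact Fuchsian groups with rational entries are dense in Teichm\"uller space \cite{tak}. The proof of this fact gives no control on denominators, and so one is led to ask whether $\PSL_2(\Z[1/p])$ contains a closed surface group for every prime $p$. This belongs to a circle of questions on the subgroups of $\PSL_2(\Z[1/p])$ which includes Serre's coherence problem, see \cite{bfml}. Explicit groups with particular denominators have been constructed \cite{mag,lonrei,vin}, but to our knowledge the question has remained open for general $p$. No family of matrices with entries in $\Z[t,t^{-1}]$ can supply Fuchsian examples, see Remark \ref{rem:nofam}.

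The most general source of surface subgroups is the method of Kahn and Markovi\'c \cite{km1}, in which equidistributed pairs of pants are glued together. It has been extended to uniform lattices in semi-simple groups satisfying a flip assumption \cite{klm}, to uniform lattices in $\mathrm{SO}(2n,1)$ \cite{kahrao} and to cusped hyperbolic 3-manifolds \cite{kahwri}; see \cite{edezsh,gentwo} for other recent results on lattices in real Lie groups. The lattice $\PSL_2(\Z[1/p])\subset\PSL_2(\R)\times\PSL_2(\Q_p)$ presents two difficulties at once. First, a geodesic in the hyperbolic plane has two sides, and the numbers of pants on these sides need not agree. For closed surfaces this imbalance is corrected by the good pants homology of \cite{km2}. Second, the lattice is not uniform, and the example of $\PSL_2(\Z)$ shows that a cusp can make the imbalance impossible to correct.

In this work we show that every torsion-free nonelementary convex cocompact Fuchsian subgroup of a group $\Gamma$ as in the abstract lies in a cocompact Fuchsian subgroup of $\Gamma$, see Theorem \ref{thm:main}. If $\Gamma$ is discrete in $\PSL_2(\R)$, the embedding statement of that theorem is due to Scott \cite{sco}. In all the other cases $\Gamma$ is dense in $\PSL_2(\R)$. We deduce that $\PSL_2(\mathcal{R})$ contains cocompact Fuchsian groups for every ring $\mathcal{R}\neq\Z$ of real algebraic numbers (Corollary \ref{cor:ring}), and that $\PSL_2(\Z[1/p])$ contains infinitely many commensurability classes of them (Example \ref{exa:p}). Jeon \cite{jeo} realized every admissible trace field and quaternion algebra by a closed hyperbolic surface, and he reports a related announcement of Kahn and Markovi\'c based on good pants. Corollary \ref{cor:real} prescribes, in addition, the primes at which the traces are not integral.

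Part of our argument resembles an observation of \'Alvarez \cite{alv}: the flat bundles on two copies of a decorated surface glued along boundary arcs form a groupoid, which is a reduction of a pair groupoid, and four copies give a double groupoid. We consider flat bundles with the discrete structure group $\Gamma$, and we study a real valued cocycle where \cite{alv} studies a Poisson structure. By convex duality, the obstruction to closing up a surface is a functional $\psi$ on closed geodesics which is nonnegative on all boundaries; compare with the use of rotation numbers in \cite{cal}. In \S\ref{sec:surf} we show that $\psi$ almost vanishes on the boundary of most long pairs of pants. In \S\ref{sec:dou} we derive a relation on a double groupoid, turn $\psi$ into a cocycle on a groupoid of doubles, and evaluate this cocycle on a doubled pair of pants. Lemmas \ref{lem:squ} and \ref{lem:dou} are counterparts, for functionals, of the square and rotation lemmas of \cite{km2}. The cusps are treated in Appendix \ref{app:cusp}, where we use a second place to move around them.

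\section{Preliminaries}

\subsection{$S$-arithmetic groups and mixing}\label{subsec:ari}
Let $k\subset\R$ be a number field, let $v_0$ be the corresponding place and let $\mathbf{B}$ be a quaternion algebra over $k$ which splits at $v_0$. Let $S$ be a finite set of places containing the archimedean ones and let $\mathfrak{O}\subset\mathbf{B}$ be an order over the ring of $S$-integers. We always assume that
\begin{equation}\label{eq:ass}
(k,\mathbf{B},S)\neq(\Q,M_2(\Q),\{\infty\}).
\end{equation}
Put $G_0=\PSL_2(\R)$ and $G=G_0\times H$, where $H$ is the product of the groups $\mathrm{SL}_2(k_v)/\{\pm1\}$ over the places $v\in S-\{v_0\}$ at which $\mathbf{B}$ splits. The group $\Gamma=\mathfrak{O}^1/\{\pm1\}$ of norm one elements is a lattice in $G$, and $X=\Gamma\backslash G$ is compact unless $\mathbf{B}\cong M_2(k)$ \cite{plarap}. By \eqref{eq:ass}, {\em if $X$ is not compact, then neither is $H$}. The projection $\Gamma\to G_0$ is injective. We let $G$ act on the upper half plane $\HH$ and on $\R\cup\{\infty\}$ through $G_0$, and we call an element {\em hyperbolic} if its $G_0$-component is. The Haar measure is normalized so that $X$ has volume one.

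For $g\in G$ put $|g|=\max_v\min_\pm\log(1+\|\pm g_v-1\|)$, using operator norms. Then
\begin{equation}\label{eq:norm}
|gh|\leq|g|+|h|,\qquad |g^{-1}|=|g|,\qquad |ghg^{-1}|\leq e^{2|g|}|h|.
\end{equation}
So $|g^{-1}h|$ is a proper left invariant metric on $G$. It descends to $X$, where right translation by $g$ is $e^{2|g|}$-Lipschitz. We denote by $\|F\|$ the sum of the supremum norm and the Lipschitz constant of a function $F$.

\begin{thm}[Exponential mixing]\label{thm:mix}
There are $C,\kappa>0$ such that, for all bounded Lipschitz functions $F_1,F_2$ on $X$ and all $g\in G$,
\[ \Big|\int_X F_1(x)F_2(xg)\,dx-\int_XF_1\int_XF_2\Big|\leq C\|F_1\|\|F_2\|e^{-\kappa|g|}. \]
\end{thm}
This is the standard consequence of strong approximation and of the spectral gap for congruence subgroups \cite{geljac,clo}. See \cite[\S3]{gmo} for the decay of matrix coefficients; the Lipschitz form follows by smoothing, as in \cite[Appendix]{klemar}.

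The {\em height} of $x\in X$ is its distance to the identity coset. Apply Theorem \ref{thm:mix} to a bump function supported in height $\leq1$, a cutoff function supported in height $\geq n$ and an element $g$ with $|g|=n-2$. The correlation vanishes, and hence
\begin{equation}\label{eq:vol}
\operatorname{vol}\{x\in X\mid\operatorname{height}(x)\geq n\}=O(e^{-\kappa n}).
\end{equation}
Also, by \eqref{eq:norm}, the map $h\mapsto xh$ is injective on a ball whose radius is a fixed multiple of $e^{-2\operatorname{height}(x)}$.

\subsection{Arcs and their shapes}
Consider the following elements of $G_0\subset G$:
\[ a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad s=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad n^-_\xi=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\quad n^+_\eta=\begin{pmatrix}1&\eta\\0&1\end{pmatrix}. \]
Let $I=\{z\in\R\cup\{\infty\}\mid |z|>1\}$, so that $sI=(-1,1)$ is the complement of its closure $\bar I$, and put
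\[ G_+=\{g\in G\mid g\bar I\subset I\}. \]
This is an open semigroup of hyperbolic elements. It is preserved by the anti-automorphism $g^*=sg^{-1}s$. It is also preserved by the {\em mirror} $\sigma$, which is conjugation by $\operatorname{diag}(1,-1)$ on $G_0$ and the identity on $H$.

An {\em arc} from $x\in X$ to $y\in X$ is an element $g\in G_+$ such that $xg=y$; the endpoints are part of the data. Arcs are concatenated by multiplying from left to right. We write $\bar x=xs$, so the {\em reverse} $g^*$ is an arc from $\bar y$ to $\bar x$. Let $\mathcal{C}$ be the set of conjugacy classes of hyperbolic elements of $\Gamma$ and let $\bar c$ be the inverse of $c\in\mathcal{C}$. A {\em loop} $(x,g)$ is an arc from $x$ to $x$. It determines the class of $\tilde xg\tilde x^{-1}\in\Gamma$, where $\tilde x\in G$ lifts $x$. This class does not change if $(x,g)$ is replaced by $(xh,h^{-1}gh)$, and reversal inverts it.

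Put $L=\{a_t\}_{t\in\R}\times H$ and $\mathcal{Z}=(-1,1)\times L\times(-1,1)$. From now on $R$ is a large integer. We say that
\[ g=n^-_\xi\,\ell a_R\,n^+_\eta \]
has {\em shape} $(\xi,\ell,\eta)\in\mathcal{Z}$. Then $g^*$ has shape $(\eta,\ell^*,\xi)$ and $\sigma(g)$ has shape $(-\xi,\ell,-\eta)$. In these coordinates the Haar measure is $e^R\lambda$, for a measure $\lambda$ of full support on $\mathcal{Z}$ which does not depend on $R$.

\begin{lem}\label{lem:sha}
Let $g$ have its shape $(\xi,\ell,\eta)$ in a compact set $\Omega\subset\mathcal{Z}$. The following statements hold for large $R$, with constants independent of $R$.
\begin{enumerate}
\item The intervals $g\bar I$ and $g^{-1}s\bar I$ lie within $O(e^{-R})$ of $1/\xi$ and $-\eta$ respectively, in a round metric on the circle. In particular $g\in G_+$.
\item Let $p,p'$ range over compact subsets of $G$ such that $p(1/\xi)\in I$ and $p'^{-1}(-\eta)\in sI$ on $\Omega$. Then the shape of $pgp'$ lies in a fixed compact subset of $\mathcal{Z}$.
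\item If $|p|,|p'|\leq\rho$ with $\rho$ small, the shapes of $g$ and $pgp'$ differ by $O(\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) holds because $n^+_\eta\bar I$ stays away from $0$ and $n^-_{-\xi}s\bar I$ stays away from $\infty$. For the other two, write $pn^-_\xi=n^-_{\xi_1}\ell_1n^+_{\eta_1}$ and $n^+_\eta p'=n^-_{\xi_2}\ell_2n^+_{\eta_2}$. All these factors are bounded, and $\xi_1,\eta_2$ lie in a compact subset of $(-1,1)$. Multiplying out $n^+_{\eta_1}\ell a_Rn^-_{\xi_2}$, we see that the shape of $pgp'$ is $(\xi_1,\ell_1\ell\ell_2,\eta_2)$ up to an error $O((|\eta_1|+|\xi_2|)e^{-R})$.
\end{proof}

We count arcs by the thickening argument of Margulis, see \cite{eskmcm}.
\begin{lem}\label{lem:cou}
There is $\delta>0$ such that, if $F$ is a Lipschitz function supported in a compact set $\Omega\subset\mathcal{Z}$ and $x,y\in X$ have height at most $2\delta R$, then
\[ e^{-R}\sum_{g:\,xg=y}F(\operatorname{shape}g)=\int F\,d\lambda+O_\Omega(\|F\|e^{-\delta R}). \]
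\end{lem}
\begin{proof}
Let $\rho=e^{-5\delta R}$ and let $\beta\geq0$ be a bump function on $G$ of integral one, supported in the ball of radius $\rho$. Let $\beta_x$ be its pushforward under $h\mapsto xh$. Since $\rho$ is much smaller than the injectivity radius at $x$ and $y$, we can arrange that $\|\beta_x\|,\|\beta_y\|\leq\rho^{-N}$, with $N$ depending only on $G$. Put $f(g)=e^{-R}F(\operatorname{shape}g)$. Unfolding gives
\[ \iint\beta(h)\beta(h')\sum_{xg=y}f(h^{-1}gh')\,dh\,dh'=\int_Gf(g)\int_X\beta_x(z)\beta_y(zg)\,dz\,dg. \]
By Theorem \ref{thm:mix}, the right hand side is $\int F\,d\lambda+O(\|F\|\rho^{-2N}e^{-\kappa R/2})$. Choose $\delta$ with $(10N+1)\delta\leq\kappa/2$. By Lemma \ref{lem:sha}(3), the left hand side differs from $\sum f(g)$ by $O(\rho\|F\|)$ times the analogous expression for a fixed cutoff function equal to one near $\Omega$. That expression is bounded by what we have just seen.
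\end{proof}

In particular, any two points of $X$ are joined by an arc. If the points lie in a compact set, the arc can be taken from a fixed compact subset of $G_+$.

\section{Closed surfaces and flat bundles over decorated surfaces}\label{sec:surf}
A {\em $\Gamma$-surface} is a compact oriented hyperbolic surface with geodesic boundary, possibly empty or disconnected, which is equipped with an atlas of orientation preserving isometric charts to $\HH$ whose transition maps lie in $\Gamma$. The convex core of a torsion-free nonelementary convex cocompact Fuchsian subgroup of $\Gamma$ is a $\Gamma$-surface. Conversely, the holonomy of a closed connected $\Gamma$-surface is an isomorphism onto a cocompact Fuchsian subgroup of $\Gamma$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma$ be as in \S\ref{subsec:ari} and let $\Gamma'\subset\Gamma$ have finite index. Then every connected $\Gamma'$-surface embeds in a closed $\Gamma'$-surface. In particular, every torsion-free nonelementary convex cocompact Fuchsian subgroup of $\Gamma'$ is contained in a torsion-free cocompact Fuchsian subgroup of $\Gamma'$.
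\end{thm}

The usual double of a $\Gamma$-surface is of no use here, because the reflections in its boundary geodesics need not normalize $\Gamma$. We replace it as follows. Orient each boundary component of a $\Gamma$-surface $\Sigma$ so that $\Sigma$ lies on its left; its holonomy is then an element of $\mathcal{C}$. Let $W$ be the real vector space generated by $\mathcal{C}$ with the relations $\bar c=-c$, and let $\partial\Sigma\in W$ be the sum of the boundary classes.

Two boundary components with classes $c$ and $\bar c$ can be glued: in suitable charts both are the quotient of the axis of some $\gamma\in c$ by $\langle\gamma\rangle$, and the surfaces lie on opposite sides of this axis. If $\partial\Sigma=0$, there is an involution $\iota$ on the set of boundary components which inverts their classes. Gluing each component $e$ of one copy of $\Sigma$ to the component $\iota(e)$ of a second copy, we get a closed $\Gamma$-surface
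\begin{equation}\label{eq:dou}
\widehat\Sigma=\Sigma\cup_\iota\Sigma
\end{equation}
which contains $\Sigma$. So we have to study the convex cone $K\subset W$ generated by the boundaries of all $\Gamma$-surfaces. We shall see that it is a linear subspace.

\subsection{Decorations}
A {\em tripod} is a $\Gamma$-orbit of triples $(y_i)_{i\in\Z/3}$ in $G$ such that the intervals $y_i\bar I$ are pairwise disjoint and in counterclockwise order. We also denote by $y_i$ the images in $X$. The {\em corners} of the tripod are the arcs $T_i=sy_i^{-1}y_{i+1}$ from $\bar y_i$ to $y_{i+1}$.

\begin{defi}
A {\em decoration} of a finite trivalent ribbon graph consists of:
\begin{enumerate}
\item a tripod for each vertex, with entries $y_h$ indexed by the half edges $h$ at that vertex in their cyclic order;
\item an arc from $y_h$ to $\bar y_{h'}$ for each oriented edge $(h,h')$, opposite orientations being given reverse arcs.
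\end{enumerate}
Each boundary cycle of the ribbon graph determines a {\em boundary loop}, in which edge arcs alternate with corners.
\end{defi}

\begin{lem}\label{lem:dec}
A decorated ribbon graph determines a $\Gamma$-surface whose boundary classes are the classes of the boundary loops. Every connected $\Gamma$-surface with nonempty boundary arises in this way.
\end{lem}
\begin{proof}
We can assume that the graph is connected. Lift the decoration to $G$ over the universal covering tree. The lift is equivariant for a morphism from the fundamental group of the graph to $\Gamma$. Let $\Pi_h\subset\HH$ be the half plane with ideal boundary $y_hI$. Assign to each vertex the complement of its three half planes, and to each edge $(h,h')$ the strip $\Pi_h\cap\Pi_{h'}$. These regions are arranged as the tree is, and the distances between their sides are bounded below, so they tile $\HH$. Hence the fundamental group acts freely and properly, and the quotient is the interior of the thickened graph. The boundary loops are hyperbolic, so the convex core is compact. At a corner, the axis of a boundary loop runs from $y_iI$ to $y_{i+1}I$ and has the limit points in $y_{i+2}I$ on its left. This proves the first claim.

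Conversely, cut a $\Gamma$-surface along orthogeodesics into right-angled hexagons and develop each hexagon in $\HH$. The three half planes which lie beyond its orthogeodesic sides have disjoint closures in $\HH\cup\R\cup\{\infty\}$. Enlarge them slightly and choose $y_0,y_1,y_2\in G$ representing them. Because of the enlargement, the element which relates $y_h$ to $\bar y_{h'}$ across an orthogeodesic lies in $G_+$.
\end{proof}

\begin{exa}\label{exa:ins}
For $\epsilon>0$ choose $q_\epsilon\in G_0$ such that $(sa_\epsilon,a_\epsilon,q_\epsilon)$ defines a tripod. Then every $x\in X$ carries the tripod $\mathfrak{t}_\epsilon(x)=(xsa_\epsilon,xa_\epsilon,xq_\epsilon)$. Its corner $T_0$ is the arc $a_{2\epsilon}$ from $xa_{-\epsilon}$ to $xa_\epsilon$. This allows us to insert a vertex between two consecutive arcs.
\end{exa}

\begin{exa}\label{exa:the}
Two tripods $y,y'$ and three arcs $A_i$ from $y_i$ to $\bar y'_{-i}$ decorate a theta graph. The resulting surface is a pair of pants with boundary loops
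\[ c_i=A_i\,T'_{-i}\,A_{i-1}^*\,T_{i-1},\qquad i\in\Z/3. \]
\end{exa}

\subsection{Tame classes and admissible functionals}\label{subsec:tame}
Fix a compact symmetric neighborhood $Q$ of the identity which generates $H$, and put $\Lambda=\{a_t\mid \frac12\leq t\leq\frac32\}\times Q$. Fix also a compact set $X_0=X_0s\subset X$. If $X$ is compact we take $X_0=X$; otherwise $Q$ and $X_0$ are specified in Appendix \ref{app:cusp}.

We say that $c\in\mathcal{C}$ is {\em $m$-tame} if it is the class of a concatenation of $m$ arcs which belong to $\Lambda$ and have their endpoints in $X_0$. In that case $\bar c$ is $m$-tame as well.

\begin{lem}\label{lem:lad}
There is a finite set $\mathcal{C}_0\subset\mathcal{C}$ with the following property. If $m$ is even and $c$ is $m$-tame, there is a $\Gamma$-surface whose boundary consists of $c$ and at most $m$ classes from $\mathcal{C}_0$.
\end{lem}
\begin{proof}
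Let $g_i\in\Lambda$ be the arcs, going from $x_i$ to $x_{i+1}$ for $i\in\Z/m$. Join the tripods $\mathfrak{t}_{1/8}(x_i)$ in a cycle by the arcs $a_{-1/8}g_ia_{-1/8}$. Then join the remaining half edge at $i$ to the one at $1-i$, using arcs from a fixed compact subset of $G_+$. One boundary loop has class $c$. Each of the others runs backwards along the cycle and along the new edges, visiting the vertices $i,i-1,2-i,1-i$ for some $i$. So there are at most $m$ of them and each has at most four edges. They are therefore loops $(x,g)$ with $x$ and $g$ in fixed compact sets. Since $\Gamma$ is discrete in $G$, such loops give finitely many classes.
\end{proof}

Let $V\subset W$ be the finite-dimensional span of $\mathcal{C}_0$ and consider the linear subspace
\[ W'=\{\omega\in W\mid \omega\in K+V\text{ and }-\omega\in K+V\}. \]
A linear functional $\psi:W'\to\R$ is {\em admissible} if it is nonnegative on $K\cap W'$. {\em We fix such a $\psi$ until the end of the proof of Proposition \ref{pro:van}}, and we evaluate it on a loop by taking the class of the loop. Lemma \ref{lem:lad}, applied to $c$ and $\bar c$, shows that
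\begin{equation}\label{eq:lin}
\text{if $c$ is $2R$-tame, then $c\in W'$ and $\psi(c)=O(R)$.}
\end{equation}

\subsection{Mirror symmetric decorations of a pair of pants}\label{subsec:mir}
Let $r=a_{-t}r_0a_t$, where $r_0$ is the counterclockwise rotation by $2\pi/3$ about $\sqrt{-1}$ and $t$ is so large that $(1,r,r^2)$ defines a tripod. We call $(y,yr,yr^2)$ the {\em standard tripod} at $y\in X$. All its corners are equal to $T=sr$. Since $\sigma(r)=r^{-1}$, we have
\[ \sigma(T)=T^*. \]
Take a compactly supported Lipschitz function $\chi\geq0$ on $\mathcal{Z}$ with $\int\chi\,d\lambda=1$ which is invariant under $*$ and $\sigma$, and put $f(g)=e^{-R}\chi(\operatorname{shape}g)$. We write $\varepsilon_R$ for any quantity which decays exponentially in $R$, and we compare measures in total variation.

For $U\in\{T,T^*\}$, let $\mathcal{L}_U$ be the space of triples $(x,g,g')$ such that $g,g'\in\operatorname{supp}f$ and $h=gUg'U$ is a loop at $x\in X$. We call $x$ and $x'=xgU$ the {\em vertices} of the triple. Define a measure $\tau_U$ on $\mathcal{L}_U$ by
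\begin{equation}\label{eq:tau}
\begin{aligned}
\int F\,d\tau_U&=\iint_{X\times X}\ \sum_{xgU=x',\ x'g'U=x}f(g)f(g')F\,dx\,dx'\\
&=\int_X\sum_{xh=x}\int_Gf(g)f(g')F\,dg\,dx,
\end{aligned}
\end{equation}
where $g'$ is determined by $g$ and $h$ in the second line. Let $\tau'_U$ be the restriction of $\tau_U$ to the triples whose vertices have height at most $\delta R$. Let $\nu$ be the measure on $\mathcal{C}$ obtained from $\tau'_T$ by taking the class of $(x,h)$, and let $\bar\nu$ be its image under inversion.

Choose a smooth map $w:I\times sI\to G_0$ such that $w(\alpha,\alpha')$ sends $(\infty,0)$ to $(\alpha,\alpha')$. For $h\in G_+$, let $w_h$ be its value at the attracting and repelling fixed points of $h$. On $\mathcal{L}_U$ we have
\begin{equation}\label{eq:axis}
w_h=w\big(1/\xi,U^{-1}(-\eta')\big)+O(e^{-R}),\qquad h=w_h\,\ell_ha_{2R}\,w_h^{-1},
\end{equation}
where $\ell_h\in L$ is bounded independently of $R$, and $(\xi,\ell,\eta)$, $(\xi',\ell',\eta')$ are the shapes of $g,g'$. The first formula follows from Lemma \ref{lem:sha}(1), and it shows that $w_h$ is bounded. For the second, note that the upper left entries of $n^+_\eta Un^-_{\xi'}$ and $n^+_{\eta'}Un^-_\xi$ are bounded away from zero, since $U\bar I$ is disjoint from $s\bar I$. So the real trace of $h$ is comparable to $e^R$ in absolute value, while its $H$-component is bounded.

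\begin{lem}\label{lem:mir}
The measure $\tau'_T$ has mass $1+\varepsilon_R$ and the following statements hold.
\begin{enumerate}
\item The measures $\nu$ and $\bar\nu$ differ by $\varepsilon_R$.
\item The map $\Phi(x,g,g')=(xw_ha_1w_h^{-1},g,g')$ changes $\tau'_T$ by $\varepsilon_R$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $C$ be a constant. By Lemma \ref{lem:cou} and \eqref{eq:vol}, the restrictions of $\tau_U$ to heights $\leq\delta R-C$ and to heights $\leq\delta R+C$ both have mass $1+\varepsilon_R$. Therefore, a bijection $\mathcal{L}_U\to\mathcal{L}_{U'}$ which takes $\tau_U$ to $\tau_{U'}$ and moves the vertices a bounded distance takes $\tau'_U$ to $\tau'_{U'}$ up to $\varepsilon_R$. We apply this remark to three maps.

The first is the reversal $(x,g,g')\mapsto(\bar xT^*,g'^*,g^*)$ from $\mathcal{L}_T$ to $\mathcal{L}_{T^*}$. It multiplies both vertices by $sT^*$, it respects the measures by the first line of \eqref{eq:tau}, and it inverts the class.

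The second is the map from $\mathcal{L}_T$ to $\mathcal{L}_{T^*}$ given by
\[ (x,g,g')\mapsto(x\mu_h,\sigma(g),\sigma(g')),\qquad \mu_h=w_h\,\sigma(w_h)^{-1}. \]
Since $\sigma$ fixes $L$ pointwise, $\sigma(h)=\mu_h^{-1}h\mu_h$ and the class is preserved. Fix a hyperbolic $\gamma\in\Gamma$ and $z\in G_0$ sending $(\infty,0)$ to its attracting and repelling points. On the lifts $\tilde x$ such that $h=\tilde x^{-1}\gamma\tilde x$, the map reads $\tilde x\mapsto z\,\sigma(z^{-1}\tilde x)$. This is an involution which preserves the Haar measure. So the second map is a bijection and it respects the measures, by the second line of \eqref{eq:tau}. It multiplies the vertices by the bounded elements $\mu_h$ and $\mu_{h'}$, where $h'=g'TgT$. Comparing these two maps we get (1).

Finally, $\Phi$ reads $\tilde x\mapsto za_1z^{-1}\tilde x$, so it is a bijection which preserves $\tau_T$. It multiplies the vertices by the bounded elements $w_ha_1w_h^{-1}$ and $w_{h'}a_1w_{h'}^{-1}$, and (2) follows.
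\end{proof}

\begin{prop}\label{pro:tame}
The classes which are not $2R$-tame have $\nu$-measure $O(R^{-2})$.
\end{prop}
If $X$ is compact this is immediate from \eqref{eq:axis}: for large $R$, the element $\ell_ha_{2R}$ is a product of $2R$ elements of $\Lambda$. The other case is proved in Appendix \ref{app:cusp}. This is the only step which uses \eqref{eq:ass}.

\begin{defi}
Let $F$ be a partially defined real function of $n$ {\em variable arcs}, each of which ranges over the arcs between two fixed points of $X$. We say that $F$ is {\em negligible}, and we write $F\approx0$, if the following holds for every compact $\Omega\subset\mathcal{Z}$ and every $\epsilon>0$. Among the $n$-tuples with shapes in $\Omega$, the number of those at which $F$ is undefined or $|F|>\epsilon$ is $o(e^{nR})$ as $R\to\infty$.
\end{defi}

An expression involving $\psi(c)$ is undefined if $c\notin W'$. Sums of negligible functions are negligible. By Lemma \ref{lem:cou}, a variable has $O(e^R)$ values with shapes in $\Omega$, and at least a positive multiple of $e^R$ if $\Omega$ has nonempty interior. So we can add or delete variables on which $F$ does not depend, and a negligible constant is zero. By Lemma \ref{lem:sha}(2), negligibility is preserved if we substitute $A^*$, $EA$ or $AE$ for a variable, where $A$ is a new variable and $E$ is a fixed arc.

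\begin{prop}\label{pro:pan}
Fix two tripods $y,y'$ and let the arcs $A_i$ of Example \ref{exa:the} be variable. Then $\psi(c_0)+\psi(c_1)+\psi(c_2)\approx0$.
\end{prop}
\begin{proof}
{\em Step (1)}. We first average over standard tripods. Define a measure $M$ on decorated theta graphs by integrating over the standard tripods at two points of height at most $\delta R$, and summing over the three arcs with weight $\prod_if(A_i)$. Summing over the arc which does not occur in $c_i$ gives a factor $1+\varepsilon_R$, by Lemma \ref{lem:cou}. So the distribution of $c_i$ under $M$ is $\nu$ up to $\varepsilon_R$; the bounded change in the height cutoff is harmless, as in Lemma \ref{lem:mir}.

Let $\psi_R$ be equal to $\psi$ on the $2R$-tame classes and to zero on the others. It is odd under inversion and it is $O(R)$ by \eqref{eq:lin}. Lemma \ref{lem:mir}(1) gives
\[ \int\sum_i\psi_R(c_i)\,dM=\varepsilon_R. \]
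The pants with a boundary class which is not $2R$-tame have measure $O(R^{-2})$, so they contribute $O(R^{-1})$ to this integral. On all the other pants the integrand is $\sum_i\psi(c_i)$, which is nonnegative because $\psi$ is admissible. By Markov's inequality, for each $\epsilon>0$ the set where $\sum_i\psi(c_i)$ is undefined or exceeds $\epsilon$ in absolute value has $M$-measure $o(1)$.

{\em Step (2)}. Now consider the given tripods, lifted to $G$. By compactness, it is enough to count the exceptional triples whose shapes are close to three given shapes $(\xi_i,\ell_i,\eta_i)$. The points $y_i(1/\xi_i)$ are in counterclockwise order, so there is $z\in G$ such that $zr^i\infty=y_i(1/\xi_i)$ for all $i$. Choose $z'$ in the same way for $y'$ and the reverse arcs.

Replace $y,y'$ by the standard tripods at any two points close to $z,z'$, and multiply each $A_i$ on both sides by the elements which relate its old and new endpoints. By Lemma \ref{lem:sha}(2), the new arcs have shapes in a fixed compact set $\Omega'$. This operation is injective on triples and it does not change the classes $c_i$. Take $\chi>0$ on $\Omega'$. Then the number of exceptional triples is at most a constant times $e^{3R}$ times the measure estimated in Step (1).
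\end{proof}

\section{Doubles of decorated surfaces and groupoid cocycles}\label{sec:dou}
An arc describes a flat $\Gamma$-bundle over a strip with decorated ends. A pair of arcs with the same endpoints describes a bundle over two copies of the strip glued along their ends, and these doubles form a pair groupoid, as in \cite{alv}. In this section we show that $\psi$ induces a cocycle on this groupoid which is also additive under concatenation. Doubling a pair of pants will then force $\psi$ to vanish on $K$.

\subsection{The double groupoid relation}
Let $A,A'$ be arcs from $x$ to $y$ and let $B,B'$ be arcs from $y$ to $x$. Such quadruples form a double groupoid, namely the product of two pair groupoids. The function
\[ \square(A,A';B,B')=\psi(AB)-\psi(A'B)-\psi(AB')+\psi(A'B') \]
is additive for both multiplications.

\begin{lem}\label{lem:squ}
If the four arcs are variable, then $\square(A,A';B,B')\approx0$. This remains true if $A$ and $A'$ are obtained from one variable by concatenating fixed arcs, or $B$ and $B'$ are so obtained from another variable, or both.
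\end{lem}
\begin{proof}
Fix $\Omega$. If $\epsilon$ is small, the arcs $a_{-\epsilon}Aa_{-\epsilon}$ and $a_{-\epsilon}Ba_{-\epsilon}$ have shapes in a compact subset of $\mathcal{Z}$ whenever $A,B$ have shapes in $\Omega$. They join the tripods $\mathfrak{t}_\epsilon(x)$ and $\mathfrak{t}_\epsilon(y)$ in a cycle. Join the two remaining half edges by a variable arc $C$. We get a theta graph in which one boundary loop has the class of $AB$, a second one depends only on $(A,C)$ and the third one depends only on $(B,C)$. Apply Proposition \ref{pro:pan} to the four pants given by $A$ or $A'$, $B$ or $B'$, and the same $C$. In the alternating sum all the terms which contain $C$ cancel, and the first claim follows.

For the second claim, introduce new variables $A'',B''$ and factor $(A,A')$ and $(B,B')$ through them. This expresses $\square(A,A';B,B')$ as a sum of four terms, each of which involves four distinct variables.
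\end{proof}

\subsection{The cocycle on the groupoid of doubles}
Let $\mathcal{G}$ be a finite set of fixed arcs which is closed under reversal. We view it as a directed graph with vertices in $X$, and we extend functions on its edges additively to directed paths.

\begin{prop}\label{pro:coc}
There are functions $\varphi(E)$, $E\in\mathcal{G}$, of finitely many auxiliary variable arcs such that $\varphi(E^*)=-\varphi(E)$ and
\begin{equation}\label{eq:coc}
\psi(APB)-\psi(AP'B)\approx\varphi(P)-\varphi(P').
\end{equation}
Here $P,P'$ are any two paths in $\mathcal{G}$ from $x$ to $y$, $o\in X$ is any point, and $A,B$ are new variable arcs from $o$ to $x$ and from $y$ to $o$.
\end{prop}
\begin{proof}
Denote the left hand side by $d(P,P')$. Lemma \ref{lem:squ}, applied to $(AP,AP';B,B')$ and to $(A,A';PB,P'B)$, shows that $d(P,P')$ does not depend on the choice of the variables $A,B$, up to negligible functions. Neither does it depend on $o$. Indeed, if $E$ is an arc from $o'$ to $o$ and $B'$ goes from $y$ to $o'$, the loops $(EA)PB'$ and $AP(B'E)$ have the same class. By reversing loops we then get
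\begin{equation}\label{eq:odd}
d(P^*,P'^*)\approx-d(P,P').
\end{equation}

Now fix $o$. For each vertex $x$ of $\mathcal{G}$, take variable arcs $A_x$ from $o$ to $x$ and $B_x$ from $x$ to $o$. For a path $P$ from $x$ to $y$ put
\[ \varphi_0(P)=\psi(A_xPB_y)-\psi(A_yB_y). \]
Then $d(P,P')\approx\varphi_0(P)-\varphi_0(P')$. If $P''$ is a path from $y$ to $z$, we have
\[ \varphi_0(PP'')-\varphi_0(P)-\varphi_0(P'')=\square(A_xP,A_y;P''B_z,B_y)\approx0. \]
So $\varphi_0$ is additive up to negligible functions. By \eqref{eq:odd}, the function $\varphi(E)=\frac12(\varphi_0(E)-\varphi_0(E^*))$ satisfies \eqref{eq:coc}.
\end{proof}

Note that $\varphi(P)\approx\varphi(P')$ whenever $P$ and $P'$ concatenate to the same arc. In the next two proofs, $\mathcal{G}$ is taken large enough to contain the finitely many fixed arcs that are used.

\subsection{The double of a pair of pants}
\begin{lem}\label{lem:dou}
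The corners of any tripod satisfy $\varphi(T_0)+\varphi(T_1)+\varphi(T_2)\approx0$.
\end{lem}
\begin{proof}
Let $y$ be the tripod. Fix $o\in X$ and arcs $E_i$ from $y_i$ to $o$, and let $A_i$ be variable arcs from $o$ to $\bar o$, for $i\in\Z/3$. We decorate two theta graphs, with the tripod $y$ at all four vertices. The first one has the arcs $E_iA_iE_{-i}^*$ and the second one has the arcs $E_iA_{-i}E_{-i}^*$. Thus the two pants contain the same three long strips in opposite cyclic orders, and their boundaries cancel along these strips, as they do in a double.

To make this explicit, let $P_i=E_i^*T_iE_{i+1}$, which is a path from $\bar o$ to $o$. Up to cyclic permutation, the boundary loops of the first pair of pants and the reverses of the boundary loops of the second one are, respectively,
\[ A_iP_{-i}A_{i-1}^*P_{i-1}\qquad\text{and}\qquad A_iP_{i-1}^*A_{i-1}^*P_{-i}^*,\qquad i\in\Z/3. \]
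Add the relations of Proposition \ref{pro:pan} for the two pants and apply \eqref{eq:coc} twice for each $i$. We obtain
\[ 0\approx\sum_i\big(\varphi(P_{-i})-\varphi(P_{i-1}^*)+\varphi(P_{i-1})-\varphi(P_{-i}^*)\big)=4\sum_i\varphi(P_i)=4\sum_i\varphi(T_i).\qedhere \]
\end{proof}

\begin{prop}\label{pro:van}
We have that $K\subset W'$, and every admissible functional vanishes on $K$.
\end{prop}
\begin{proof}
We first show that the class $c$ of any fixed loop $E$ lies in $W'$ and satisfies $\psi(c)\approx\varphi(E)$. Let $x$ be the base point of $E$ and write $E=a_\epsilon E_1a_\epsilon$, with $\epsilon$ so small that $E_1\in G_+$. Take two copies of the tripod $y=\mathfrak{t}_\epsilon(x)$. In the first copy join $y_1$ to $\bar y_0$ by $E_1$. In the second copy join $y_1$ to $\bar y_0$ by the concatenation $AB$ of two variable arcs. Join the two remaining half edges by a fixed arc $E_2$. The boundary loops of this decorated graph are
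\[ E_1T_0,\qquad ABT_0,\qquad B^*A^*P,\qquad\text{where } P=T_1E_2T_2E_1^*T_1E_2^*T_2. \]
The first loop has class $c$. The other two have classes in $W'$ for most values of $A,B$, by Lemma \ref{lem:squ} (which applies at least to $\psi=0$). Hence $c\in K+V$. The same argument applies to $E^*$, and so $c\in W'$.

Since $\psi$ is admissible, we have
\[ \psi(c)+\psi(B^*A^*P)-\psi(B^*A^*T_0^*)\geq0 \]
wherever this is defined. By \eqref{eq:coc} and Lemma \ref{lem:dou}, the last two terms add up, modulo negligible functions, to
\begin{align*}
\varphi(P)+\varphi(T_0)&=2\varphi(T_1)+2\varphi(T_2)+\varphi(T_0)-\varphi(E_1)\\
&\approx-\varphi(T_0)-\varphi(E_1)\approx-\varphi(E).
\end{align*}
So $\psi(c)-\varphi(E)$ is bounded below by a negligible function. The same statement for $E^*$ bounds it above, and hence $\psi(c)\approx\varphi(E)$.

Now let $\Sigma$ be a connected $\Gamma$-surface with nonempty boundary, and represent it by a decorated ribbon graph as in Lemma \ref{lem:dec}. We have just seen that $\partial\Sigma\in W'$. The boundary loops traverse each edge once in each direction and each corner exactly once. Therefore $\psi(\partial\Sigma)$ agrees, up to a negligible function, with the sum of $\varphi$ over all the corners. This sum is negligible by Lemma \ref{lem:dou}. Since $\psi(\partial\Sigma)$ is a constant, it is zero.
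\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $K\subset W'$, we have $W'=K+V$. The M.~Riesz extension theorem says that, in this situation, every linear functional on $V$ which is nonnegative on $K\cap V$ extends to a functional on $W'$ which is nonnegative on $K$. By Proposition \ref{pro:van}, every such functional vanishes on $K\cap V$. A convex cone in a finite-dimensional space either equals its linear span or lies in a closed half space of that span. So $K\cap V$ is a linear subspace.

Let $\Sigma_0$ be a connected $\Gamma$-surface. Since $-\partial\Sigma_0\in K+V$, there is $\omega\in K$ such that $\partial\Sigma_0+\omega\in K\cap V$. Then $-\partial\Sigma_0-\omega\in K$, and hence $-\partial\Sigma_0\in K$. So there are $\Gamma$-surfaces $\Sigma_1,\dots,\Sigma_n$ and real numbers $t_i>0$ such that $\sum_{i=0}^nt_i\,\partial\Sigma_i=0$. This is a homogeneous linear system with integer coefficients, so we can take the $t_i$ to be positive integers. The disjoint union $\Sigma$ of $t_i$ copies of each $\Sigma_i$ satisfies $\partial\Sigma=0$, and the closed $\Gamma$-surface \eqref{eq:dou} contains $\Sigma_0$.

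Finally, suppose that $\Sigma_0$ is a $\Gamma'$-surface and let $\Delta\subset\Gamma$ be the holonomy group of the component of $\widehat\Sigma$ which contains it. Then $\Sigma_0$ lifts to the finite cover corresponding to $\Delta\cap\Gamma'$, which is a closed $\Gamma'$-surface.
\end{proof}

\begin{rema}
The proof gives no bound on the genus of the closed surface.
\end{rema}

\subsection{Examples and applications}
\begin{coro}\label{cor:ring}
Let $\mathcal{R}$ be a unital ring of real algebraic numbers. Then $\PSL_2(\mathcal{R})$ contains a cocompact Fuchsian group if and only if $\mathcal{R}\neq\Z$.
\end{coro}
\begin{proof}
The group $\PSL_2(\Z)$ is discrete and not cocompact, so it has no cocompact subgroup. Suppose that $\alpha\in\mathcal{R}-\Z$. Let $k=\Q(\alpha)$ and let $S$ consist of the archimedean places and of the finite places at which $\alpha$ is not integral, so that \eqref{eq:ass} holds. The ring $\mathcal{O}_S$ of $S$-integers is the normalization of $\Z[\alpha]$, and hence $\Z[\alpha]$ contains a nonzero ideal of $\mathcal{O}_S$. So $\PSL_2(\Z[\alpha])$ has finite index in $\PSL_2(\mathcal{O}_S)$. Now apply Theorem \ref{thm:main} to a Schottky subgroup of $\PSL_2(\Z)$.
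\end{proof}

\begin{exa}\label{exa:p}
For every prime $p$, the group $\PSL_2(\Z[1/p])$ contains infinitely many cocompact Fuchsian groups which are pairwise incommensurable, even up to conjugacy in $\PSL_2(\R)$. To see this, consider for a hyperbolic element the ratio of its translation length on the Bruhat--Tits tree of $\PSL_2(\Q_p)$ to its translation length on $\HH$. This ratio depends only on the trace and it is unchanged by taking powers. It is bounded on a cocompact Fuchsian group, since there the translation length on $\HH$ is comparable to the word length of the conjugacy class. So its supremum is a finite commensurability invariant. The ratio is unbounded on the matrices $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ with $t\in\Z[1/p]\cap(3,4)$. Each of these matrices has a power in a Schottky subgroup, and hence in a cocompact Fuchsian subgroup by Theorem \ref{thm:main}.
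\end{exa}

\begin{rema}\label{rem:nofam}
The discrete and faithful representations of a closed surface group form a union of connected components of its space of representations in $\PSL_2(\R)$ \cite{gol}. So a representation in $\PSL_2(\Z[t,t^{-1}])$ which is Fuchsian at $t=p$ would still be Fuchsian at $t=1$, and this is impossible. In the same way, Corollary \ref{cor:ring} fails for $\Z[\alpha]$ if $\alpha$ is transcendental.
\end{rema}

The invariant trace field $k\subset\R$ and the invariant quaternion algebra $\mathbf{B}$ of a cocompact Fuchsian group are the trace field and the linear span of the subgroup generated by its squares \cite{macrei}. A third commensurability invariant is the finite set $S_f$ of finite places of $k$ at which some trace of that subgroup is not integral.

\begin{coro}\label{cor:real}
Let $k\subset\R$ be a number field, $\mathbf{B}$ a quaternion algebra over $k$ and $S_f$ a finite set of finite places. These are the invariants of a closed hyperbolic surface if and only if $\mathbf{B}$ splits at $v_0$ and at every place in $S_f$, and $(k,\mathbf{B},S_f)\neq(\Q,M_2(\Q),\emptyset)$.
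\end{coro}
\begin{proof}
The conditions are necessary. Indeed, $\mathbf{B}$ embeds in $M_2(\R)$, and at a finite place where $\mathbf{B}$ ramifies all the elements of norm one have integral trace. In the excluded case, a subgroup of finite index would be conjugate into $\PSL_2(\Z)$.

Conversely, let $S$ consist of $S_f$ and the archimedean places, and take $\Gamma$ as in \S\ref{subsec:ari}. By Lemma \ref{lem:cou}, there are elements $\gamma\in\Gamma$ with arbitrarily large trace at $v_0$ whose $H$-component lies in any given nonempty bounded open set. So we can choose $\gamma$ such that its trace is not integral at any place in $S_f$, and its spectral radius at $v_0$ exceeds its spectral radius at all the other archimedean places. Then $\operatorname{tr}\gamma^{2n}$ is not integral at any place in $S_f$ for $n\geq1$. It also generates $k$, because no other embedding of $k$ fixes it. Apply Theorem \ref{thm:main} to a Schottky subgroup of $\Gamma$ which contains a power of $\gamma$. The resulting group has invariant trace field $k$, its invariant quaternion algebra is contained in $\mathbf{B}$ and hence equal to it, and its set of nonintegral places is $S_f$.
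\end{proof}

\appendix
\section{Paths which avoid the cusps}\label{app:cusp}
Suppose that $X$ is not compact. Then $\mathbf{B}\cong M_2(k)$ and $S$ contains a place $v\neq v_0$. Let $b\in H$ be a diagonal element at $v$ with an eigenvalue of absolute value greater than one, and choose the set $Q$ of \S\ref{subsec:tame} so that it contains $b$. Let $\Z^2$ act on $X$ by $x\cdot(t,u)=xa_tb^u$. The length $|a_tb^u|$ is comparable to the maximum norm $\|(t,u)\|$. We look for paths in the orbits of this action which stay in a compact set, using a multiscale argument of the kind that is common in dependent percolation.

\subsection{Bad points at all scales}
Take a large number $n_0$ and put $n_{j+1}=n_j^{3/2}$. Choose a compact set $X_0=X_0s$ and a $1$-Lipschitz function $\beta_0:X\to[0,1]$ which equals one outside $X_0$ and satisfies $\int\beta_0\leq n_0^{-112}$. These choices depend neither on $\psi$ nor on $\chi$. Define
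\[ \beta_{j+1}(x)=\max\big\{\beta_j(x\cdot p)\beta_j(x\cdot q)\ \big|\ \|p\|,\|q\|\leq n_j^{12},\ \|p-q\|\geq n_j^9\big\}. \]
We say that $x$ is {\em $j$-bad} if $\beta_j(x)=1$.

\begin{lem}\label{lem:bad}
If $n_0$ is large enough, then $\|\beta_j\|\leq e^{C_1n_j^8}$ and $\int\beta_j\leq n_j^{-112}$ for all $j$, with $C_1$ independent of $j$ and $n_0$.
\end{lem}
\begin{proof}
By \eqref{eq:norm}, $\|\beta_{j+1}\|\leq1+2e^{Cn_{j+1}^8}\|\beta_j\|$ for a constant $C$, and the first bound follows by induction. For the second one, bound the maximum by the sum over at most $81n_j^{48}$ pairs $(p,q)$. Theorem \ref{thm:mix} gives, for some $\kappa'>0$,
\[ \int\beta_{j+1}\leq81n_j^{48}\Big(n_j^{-224}+O\big(e^{2C_1n_j^8-\kappa'n_j^9}\big)\Big)\leq n_j^{-168}=n_{j+1}^{-112}.\qedhere \]
\end{proof}

We also require $n_0$ to be so large that $\sum_j6/n_j\leq1/10$.

\begin{lem}\label{lem:path}
Let $J\subset\Z$ be a finite interval and let $z\in X$. Suppose that $za_t$ is not $e$-bad for any $t\in J$. Then there is a function $\theta:J\to\Z$ such that:
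\begin{enumerate}
\item $za_tb^{\theta(t)}\in X_0$, and consecutive values of $\theta$ differ by at most one;
\item $\theta$ vanishes on at least nine tenths of every subinterval of length at least $n_e^8$.
\end{enumerate}
\end{lem}
\begin{proof}
Call $p\in\Z^2$ $j$-bad if $z\cdot p$ is. We construct real functions $\theta_e=0,\theta_{e-1},\dots,\theta_0$, where $\theta_j$ has Lipschitz constant at most $\sum_{i\geq j}3/n_i<1/2$, such that $p_j(t)=(t,\lfloor\theta_j(t)\rfloor)$ is not $j$-bad for any $t\in J$.

Suppose that $\theta_{j+1}$ is given and write $n=n_j$. Among the $t\in J$ such that $p_{j+1}(t)$ is $j$-bad, choose a maximal family $\{t_i\}$ with mutual distances greater than $n^{11}$. Define $\theta_j$ by adding to $\theta_{j+1}$, for each $i$, the tent function of height $3n^9$ supported on $[t_i-n^{10},t_i+n^{10}]$. The tents are disjoint and their slopes are $\pm3/n$.

If $t$ is at distance greater than $n^{11}$ from all the $t_i$, then $p_j(t)=p_{j+1}(t)$ is not $j$-bad, by maximality. Suppose that $|t-t_i|\leq n^{11}$ and that $p_j(t)$ is $j$-bad. This point lies within $n^{12}$ of $p_{j+1}(t_i)$, which is $j$-bad but not $(j+1)$-bad. So the two points are at distance less than $n^9$. In particular $|t-t_i|<n^9$, and then $\theta_j(t)\geq\theta_{j+1}(t_i)+3n^9-n^9/2$. This is a contradiction, and the construction is complete.

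The function $\theta=\lfloor\theta_0\rfloor$ satisfies (1) and it vanishes outside the tents. A subinterval of length $N\geq n_e^8\geq n_j^{12}$ meets at most $2N/n_j^{11}$ tents of level $j<e$, and each of them covers at most $3n_j^{10}$ integers. Summing over $j$ we get (2).
\end{proof}

\subsection{Closing up the paths}
\begin{proof}[Proof of Proposition \ref{pro:tame} for noncompact $X$]
For $(x,g,g')\in\mathcal{L}_T$ put $z=xw_h$. By \eqref{eq:axis}, the class of the triple is the class of the loop $(z,\ell_ha_{2R})$, and $\ell_h$ lies in a fixed compact set. Now $a_{-1}\Lambda$ is a symmetric neighborhood of the identity which generates $L$. So there are a finite set $\mathcal{N}\subset L$ and an integer $n$, both independent of $R$, such that every $\ell_h$ admits a chain
\[ 1=m_0,\ m_1,\ \dots,\ m_n=\ell_h,\qquad m_{i-1}^{-1}m_ia_1\in\Lambda,\qquad m_0,\dots,m_{n-1}\in\mathcal{N}. \]
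Choose $e$ such that $R^{1/2}\leq n_e^8\leq R^{3/4}$. By Lemma \ref{lem:bad}, $\int\beta_e\leq R^{-7}$ and $\|\beta_e\|\varepsilon_R$ still decays exponentially.

{\em Step (1)}. We claim that, outside a set of $\tau'_T$-measure $O(R^{-6})$, none of the points $zma_t$ with $m\in\mathcal{N}$ and $t\in[-2R,R]\cap\Z$ is $e$-bad. Consider first $t=0$. In the integral $\int\beta_e(xw_hm)\,d\tau'_T$ we can replace $w_h$ by $w(1/\xi,T^{-1}(-\eta'))$ with an error $\varepsilon_R$, by \eqref{eq:axis}. For fixed vertices $x,x'$, Lemma \ref{lem:cou} replaces the sums over $g$ and $g'$ by integrals over their shapes against $\chi\,d\lambda$, again with an error $\varepsilon_R$. Integrating over $x$ and using the invariance of the measure on $X$, we get
\[ \int\beta_e(zm)\,d\tau'_T\leq\int_X\beta_e+\varepsilon_R=O(R^{-7}). \]
The map $\Phi^t$ replaces $zm$ by $zma_t$ and, by Lemma \ref{lem:mir}(2), it changes $\tau'_T$ by at most $|t|\varepsilon_R$. So the same bound holds for all $t$ in our range. Summing over $m$ and $t$ proves the claim.

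{\em Step (2)}. Take a triple outside this exceptional set. For $i<n$, let $\theta^i$ be the function on $[-2R,R]$ given by Lemma \ref{lem:path} for the point $zm_i$. Since $zm_na_t=za_{t-2R}$, the function $\theta^n(t)=\theta^0(t-2R)$ has the same properties for $zm_n$ on $[0,3R]$. Divide $[0,R-1]$ into $n$ intervals of almost equal length. For large $R$, Lemma \ref{lem:path}(2) allows us to choose an integer $t_i$ in the $i$th interval such that
\[ \theta^{i-1}(t_i)=0=\theta^i(t_i+1),\qquad i=1,\dots,n. \]
Put $t_{n+1}=t_1+2R$ and define elements of $L$ by
\[ l(t_1)=a_{t_1},\qquad l(t)=m_ia_tb^{\theta^i(t)}\quad\text{for }t_i<t\leq t_{i+1}. \]
All the points $zl(t)$ lie in $X_0$ and all the steps $l(t)^{-1}l(t+1)$ lie in $\Lambda$. Moreover, $l(t_1+2R)=\ell_ha_{2R}\,l(t_1)$ because $\theta^0(t_1)=0$. So these $2R$ steps form a loop in the class of $(z,\ell_ha_{2R})$, and this class is $2R$-tame.
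\end{proof}

\end{document}
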